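\documentclass[11pt, a4paper, reqno]{amsart}
\usepackage{amsmath, amssymb, amsthm, fullpage}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand\eps{\varepsilon}
\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\E{\mathsf{e}}
\newcommand\F{\mathsf{f}}
\newcommand\HH{\mathsf{h}}
\newcommand\hgt{\operatorname{ht}}
\newcommand\vol{\operatorname{vol}}
\newcommand\sym{\operatorname{sym}}
\newcommand\lee{\preccurlyeq}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title[$L$-functions at and near special points]{Rankin--Selberg and Triple Product $L$-Functions at and near Special Points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ and $g$ be Hecke--Maass cusp forms for $\mathrm{SL}_2(\Z)$ with spectral parameters $t_f$ and $t_g$. Let $T$ and $U$ be the sizes of the largest and the smallest of $|t|,t_f,t_g$. We show that $L(1/2+it,f\otimes g)$ is smaller than its convexity bound by a factor $U^{1/6}$ whenever $t$ lies within $U$ of a special point $\pm t_f\pm t_g$, with the possible exception of $O(T^\eps)$ pairs $(f,g)$. For $t_f,t_g\asymp T$ this gives
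\[
L\big(\tfrac12+i(t_f+t_g),f\otimes g\big)\ll T^{7/12+\eps},\qquad
L\big(\tfrac12+i(t_f-t_g),f\otimes g\big)\ll T^{1/2+\eps}(1+|t_f-t_g|)^{1/12}.
\]
We prove the analogous bound for triple products of three varying cusp forms. The main step is an upper bound for the mass of a Hecke eigenfunction on an arbitrary small set. It turns bounds for $L$-functions of degree two into bounds in degrees four and eight. In particular, the Lindel\"of hypothesis in degree two implies the Weyl bound at $t=t_f+t_g$, with the same exceptions.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

The size of an automorphic $L$-function at a point of the critical line is measured against its analytic conductor $C$. The functional equation yields the convexity bound $C^{1/4+\eps}$, and the Lindel\"of hypothesis predicts $C^\eps$. An exponent below $1/4$ is called subconvex, and the Weyl exponent $1/6$ is the usual benchmark. Most proofs of subconvexity average over a family. At certain points the conductor becomes much smaller while the natural family does not, and there the known bounds are weak. This paper is about such points for $L$-functions of degrees four and eight in which every parameter varies.

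\subsection{History of the problem}
For a cusp form $f$ of level one, Jutila and Motohashi \cite{JM05} proved that $L(1/2+it,f)\ll(t_f+|t|)^{1/3+\eps}$. This is the Weyl bound unless $|t|$ is close to $t_f$. Rankin--Selberg and triple product $L$-functions with one large spectral parameter were treated by Sarnak \cite{Sar01}, by Bernstein and Reznikov \cite{BR10}, and, with the Weyl exponent, by Blomer, Jana and Nelson \cite{BJN23}. Michel and Venkatesh \cite{MV10} obtained subconvexity for $\mathrm{GL}(2)\times\mathrm{GL}(2)$ in all aspects when one factor is fixed; see \cite{HY26} for explicit exponents. Moments at special points, again with one factor fixed, are studied in \cite{Li26} and the works cited there.

Fewer results allow both forms to vary. We mention Hu, Michel and Nelson \cite{HMN}, and the recent preprint of Wang \cite{Wa26}, which gives the Weyl bound for $L(1/2,f\otimes g)$ when $t_f\asymp t_g\asymp|t_f-t_g|$ and surveys earlier work at the central point. The special points were taken up by Ghosh \cite{Gh25}. For $t_f,t_g\asymp T$ he used the delta method to obtain
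\[
L\big(\tfrac12+i(t_f+t_g),f\otimes g\big)\ll T^{61/84+\eps},
\]
which saves $T^{1/42}$ over convexity. At $t=t_f-t_g\asymp T^\nu$ he saved a power of $T$, at most $T^{\nu/42}$, provided that $\nu>2/3$.

\subsection{Motivation and statements of the results}
One would like a single estimate that covers both kinds of special point, allows the parameters to have different sizes, and comes close to the Weyl bound. Given real numbers $t_1,t_2,t_3$, put
\[
U=1+\min_j|t_j|,\qquad V=1+\min_{\pm,\pm}|t_1\pm t_2\pm t_3|.
\]
We call the triple \emph{$T$-admissible} if $T/2\leq\max_j|t_j|\leq T$ and $V\leq U$. The second condition holds whenever the $|t_j|$ are the sides of a triangle. The special points are the degenerate triangles, for which $V=1$.

\begin{theorem}\label{thm1}
Let $\eps>0$ and $T\geq2$. There is a set $\mathcal E$ of $O_\eps(T^\eps)$ Hecke--Maass cusp forms for $\mathrm{SL}_2(\Z)$ with the following property. If $f$ and $g$ do not both belong to $\mathcal E$, and $(t,t_f,t_g)$ is $T$-admissible, then
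\[
L(1/2+it,f\otimes g)\ll_\eps T^{1/2+\eps}\,V^{1/4}\,U^{1/12}.
\]
\end{theorem}

\begin{theorem}\label{thm2}
Let $f,g,h$ be Hecke--Maass cusp forms for $\mathrm{SL}_2(\Z)$ of which at least two lie outside $\mathcal E$. If $(t_f,t_g,t_h)$ is $T$-admissible, then
\[
L(1/2,f\otimes g\otimes h)\ll_\eps T^{1+\eps}\,V^{1/2}\,U^{1/6}.
\]
\end{theorem}

The exponents of $U$ come from the bound of Jutila and Motohashi, which is \eqref{weyl} below with $\beta=1/3$. Any improvement of that bound carries over.

\begin{theorem}\label{thm3}
Suppose that \eqref{weyl} holds for some $\beta\in[0,1/3]$. Then $U^{1/12}$ and $U^{1/6}$ may be replaced by $U^{\beta/4}$ and $U^{\beta/2}$ in Theorems \ref{thm1} and \ref{thm2}. In particular, the Lindel\"of hypothesis for degree two $L$-functions of level one implies the Weyl bound in both theorems when $V\ll1$ and $U\asymp T$.
\end{theorem}

The conductor in Theorem \ref{thm1} is $C\asymp T^2UV$, and the conductor in Theorem \ref{thm2} is the square of this. The savings over convexity are therefore $U^{1/6}$ and $U^{1/3}$. We point out three cases.
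\begin{itemize}
\item For $t_f,t_g\asymp T$ and $t=\pm(t_f+t_g)$, the exponent $61/84$ of \cite{Gh25} becomes $7/12=49/84$. This is $C^{7/36}$. The Weyl bound would be $T^{1/2}=C^{6/36}$.
\item For $t=\pm(t_f-t_g)\asymp T^\nu$ we obtain $T^{1/2+\nu/12+\eps}$, which is subconvex for every $\nu>0$. So the conductor may drop to within any power of $T^2$, the conductor of the symmetric square at a fixed point.
\item For $t_f\asymp T$ and $t_g\asymp T^\nu$ with $0<\nu<1$, the same bound holds at all four special points.
\end{itemize}

\begin{remark}
These results fall short of the Weyl bound for all pairs in two ways. The unconditional exponent is $7/36$ rather than $1/6$. Also, we do not prove that $\mathcal E$ is empty, so Theorem \ref{thm1} says nothing about $O(T^\eps)$ of the roughly $T^4$ pairs. The set $\mathcal E$ consists of forms whose Hecke eigenvalues are extremely small at almost all primes near a small power of $T$. The Riemann hypothesis for symmetric square $L$-functions would make it empty for large $T$.
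\end{remark}

\begin{remark}
We bound a period, as in \cite{BR10} and \cite{MV10}, with test vectors modelled on the analytic newvectors of \cite{JN}. Amplification goes back to \cite{DFI93} and \cite{IS95}. Bourgain and Lindenstrauss \cite{BL03} used Hecke operators to exclude concentration on tubes, by counting returns. Our sets have no known shape, so we estimate the returns spectrally. Blomer, Khan and Young \cite{BKY13} deduced an $L^4$ bound for holomorphic forms of weight $k$ from the Weyl bound in weight $2k$. Here the Weyl bound is needed only for spectral parameters up to $U^{1/2}$. The count of $\mathcal E$ follows Duke and Kowalski \cite{DK00}.
\end{remark}

\paragraph*{\bf Notation}
We fix a small $\eta>0$ and take $T$ large in terms of $\eta$. From now on $C$ denotes an absolute constant which may change from line to line. Implied constants may depend on $\eta$ and $\eps$. We write $A\lee B$ for $A\ll T^{C\eta}B$.

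\section{Preliminaries}

\subsection{Maass forms and Eisenstein series}
By a \emph{form} of parameter $t\in\R$ we mean a Hecke--Maass cusp form for $\mathrm{SL}_2(\Z)$ of eigenvalue $1/4+t^2$, or the Eisenstein series with Hecke eigenvalues $\lambda(n)=\sum_{ab=n}(a/b)^{it}$. We always require $3\leq|t|\leq T$; the lower bound is automatic for cusp forms. The Hecke eigenvalues are real and satisfy
\begin{equation}\label{moments}
\sum_{n\leq N}\frac{\lambda(n)^2+\lambda(n)^4}{n}\ll(NT)^\eps.
\end{equation}
See \cite[Lemma 2.1]{HL94} and \cite{Li10}.

Now let $\pi$ come from a Maass or holomorphic Hecke cusp form of level one, or from a unitary Eisenstein series of level one. Let $t_\pi$ be its spectral parameter or its weight, with no restriction on size. Then
\begin{equation}\label{weyl}
L(1/2+iu,\pi)\ll_\eps(1+|u|)^{C}(1+|t_\pi|)^{\beta+\eps}
\end{equation}
holds with $\beta=1/3$, by \cite{JM05} and the Weyl bound for $\zeta(s)$. We carry the exponent $\beta$ through the proof.

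\subsection{Automorphic functions on the group}
Let $G=\mathrm{PGL}_2(\R)$, $K=\mathrm{PO}(2)$ and $X=\mathrm{PGL}_2(\Z)\backslash G$, with $\vol(X)=1$. Put
\[
n(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix}=\exp(x\E),\qquad
a(y)=\begin{pmatrix}y&0\\0&1\end{pmatrix},\qquad
n'(z)=\begin{pmatrix}1&0\\z&1\end{pmatrix}=\exp(z\F),
\]
and $a(e^u)=\exp(u\HH)$. The Casimir element is $\Omega=\HH^2-\HH+\E\F$.

A form of parameter $t$ generates a unitary principal series of $G$, on which $\Omega=-1/4-t^2$. We use two standard models of it. In the \emph{Kirillov model} a Whittaker function $W$ is identified with $W(y)=W(a(y))$. The invariant norm is that of $L^2(\R^\times,d^\times y)$, and
\begin{equation}\label{kirillov}
\E=2\pi iy,\qquad \HH=y\partial_y,\qquad \F=-\frac1{2\pi iy}\Big(\big(\HH-\tfrac12\big)^2+t^2\Big).
\end{equation}
In the \emph{induced model} $I(t)$, a vector satisfies $v(n(x)a(y)g)=\operatorname{sgn}(y)^\epsilon|y|^{1/2+it}v(g)$, where $\epsilon\in\{0,1\}$ is the parity. It is identified with $v(z)=v(n'(z))\in L^2(\R)$. For $y>0$,
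\begin{equation}\label{line}
(a(y)v)(z)=y^{1/2+it}v(yz),\qquad (n(x)v)(z)=|1+xz|^{-1-2it}\,v\Big(\frac z{1+xz}\Big).
\end{equation}
Thus $\F=\partial_z$, $\HH=\frac12+it+z\partial_z$ and $\E=-z^2\partial_z-(1+2it)z$.

A smooth vector $w$ with Whittaker function $W$ gives the function
\begin{equation}\label{fourier}
\phi_w(g)=\phi_w^0(g)+\sum_{n\neq0}\frac{\lambda(|n|)}{|n|^{1/2}}\,W(a(n)g)
\end{equation}
on $X$. For a cusp form, $\phi^0_w=0$. In the Eisenstein case, $\phi_w=\zeta(1+2it)E(\cdot,v)$, where $E(\cdot,v)$ is the usual Eisenstein series of a vector $v\in I(t)$ with $\|v\|\asymp\|w\|$. Then $\phi_w^0=\zeta(1+2it)(v+v^\vee)$, with $v^\vee\in I(-t)$ and $\|v^\vee\|=\|v\|$. In both cases $T_\ell\phi_w=\lambda(\ell)\phi_w$, where
\[
T_\ell\varphi(g)=\ell^{-1/2}\sum_{ad=\ell}\ \sum_{b\bmod d}\varphi\left(\begin{pmatrix}a&b\\0&d\end{pmatrix}g\right).
\]
The operators $T_\ell$ are self-adjoint, commute with $G$, and preserve positivity.

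We call $w$ \emph{moderate} if $\|Dw\|\ll_DT^{C\deg D}$ for every monomial $D$ in $\E,\HH,\F$. In particular $\|w\|\ll1$. For $x\in X$, let $\hgt(x)$ be the largest $y>0$ such that $x$ has a representative in $n(\R)a(y)K$. For moderate $w$, \eqref{fourier} and Sobolev's inequality give the crude bounds
\begin{equation}\label{crude}
\phi_w(x)\ll T^C\hgt(x)^{-1}\quad\text{(cusp forms)},\qquad \phi_w(x)\ll T^C\hgt(x)^{1/2}\quad\text{(Eisenstein series)}.
\end{equation}

\subsection{Period formulae}
Take three forms, at most one of them Eisenstein. If they are $f$, $g$ and the Eisenstein series of parameter $t$, in any order, put $\mathcal L=|L(1/2+it,f\otimes g)|^2$. If they are cusp forms $f,g,h$, put $\mathcal L=L(1/2,f\otimes g\otimes h)$. For smooth vectors $w_1,w_2,w_3$ in the three representations, define
\[
I(w_1,w_2,w_3)=\int_G\langle gw_1,w_1\rangle\,\overline{\langle gw_2,w_2\rangle}\,\langle gw_3,w_3\rangle\,dg.
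\]

\begin{proposition}\label{period}
If $W_1,W_2$ are the Whittaker functions of $w_1,w_2$, and $w_3=v\in I(t_3)$ has parity $\epsilon$, then $I(w_1,w_2,w_3)\asymp|\mathcal Z|^2$, where
\begin{equation}\label{Z}
\mathcal Z=\int_\R v(z)\int_{\R^\times}(n'(z)W_1)(y)\,\overline{(n'(z)W_2)(y)}\,\operatorname{sgn}(y)^\epsilon|y|^{-1/2+it_3}\,d^\times y\,dz.
\end{equation}
Moreover,
\begin{equation}\label{ichino}
\Big|\int_X\phi_{w_1}\overline{\phi_{w_2}}\phi_{w_3}\Big|^2\asymp\mathcal L\cdot I(w_1,w_2,w_3).
\end{equation}
The implied constants are absolute.
\end{proposition}

\begin{proof}
The first statement is \cite[Lemma 3.4.2]{MV10}. When one form is Eisenstein, \eqref{ichino} follows from it by Rankin--Selberg unfolding. The position of the complex conjugate does not matter, since each of the three spaces is closed under conjugation. For three cusp forms, \eqref{ichino} is Ichino's formula \cite{Ich08}. No adjoint $L$-values appear, because \eqref{fourier} is normalized by $\lambda(1)=1$.
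\end{proof}

\subsection{Boxes and heights}
Let $\delta=\delta_0U^{-1/2}$, where $\delta_0$ is a small absolute constant, and put
\[
B_C=\left\{\begin{pmatrix}e^u&x\\z&1\end{pmatrix}:\ |u|\leq C,\ |x|,|z|\leq C\delta\right\},\qquad B=B_1.
\]
Only finitely many values of $C$ will occur. We have $\vol(B_C)\asymp\delta^2$, and products and inverses of boxes lie in larger boxes. Choose $c>0$ with $B_c^{-1}B_c\subset B$, and a maximal set of $g_i\in B_C$ for which the sets $B_cg_i$ are disjoint. There are $O(1)$ such elements, and the sets $Bg_i$ cover $B_C$. Hence, for $S\subset X$,
\begin{equation}\label{doubling}
\vol(SB_C)\ll\mu(S),\qquad\text{where }\ \mu(S):=\vol(SB).
\end{equation}

The height adapted to these boxes is
\[
H(x)=\max_{\delta\leq y\leq1/\delta}\hgt(xa(y)).
\]
It satisfies $\hgt(x)\leq H(x)\leq\hgt(x)/\delta$. Also $H(xb)\asymp H(x)$ for $b\in B_C$, because $a(y)^{-1}ba(y)$ is bounded when $\delta\leq y\leq1/\delta$.

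\begin{lemma}\label{cusp}
Let $w$ be moderate. Then $\int_{\hgt\leq T^C}|\phi_w|^2\lee1$. If the form is cuspidal, then $\int_{H\geq Y}|\phi_w|^2\lee1/Y$ for all $Y>0$.
\end{lemma}

\begin{proof}
Let $Y\geq1/2$. By Parseval, the integral of $|\phi_w-\phi_w^0|^2$ over the Siegel set $y\geq Y$ is
\[
\ll\frac1Y\int_K\int_{\R^\times}|W(a(u)k)|^2\sum_{n\leq2|u|}\frac{\lambda(n)^2}n\,d^\times u\,dk.
\]
This is $\lee1/Y$ by \eqref{moments} and H\"older's inequality, since $\|kw\|\ll1$ and $\|\E kw\|\ll T^C$. The constant term contributes $\ll|\zeta(1+2it)|^2\log T$ up to height $T^C$. This proves the first claim, and the second with $\hgt$ in place of $H$. If $H(x)\geq Y$, then $\hgt(xa(2^j))\gg Y$ for some $j\ll\log T$. So the second claim follows by applying what we have proved to the moderate vectors $a(2^{-j})w$.
\end{proof}

\begin{lemma}\label{sobolev}
Let $\tau\in\R$, and let $\mathcal D$ be the set of the eight operators $(\delta\F)^{j_1}(\delta\E)^{j_2}(\HH-i\tau)^{j_3}$ with $j_1,j_2,j_3\in\{0,1\}$. If $\varphi$ is smooth on $X$ and $|\varphi|\geq R$ on $S$, then
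\[
R^2\mu(S)\ll\sum_{D\in\mathcal D}\int_{SB_C}|D\varphi|^2.
\]
\end{lemma}

\begin{proof}
Apply $|F(0)|^2\ll\int_{-1}^1(|F|^2+|F'|^2)$ to $F(u)=e^{-i\tau u}\varphi(xa(e^u))$. Then apply it to the resulting functions along $n(\delta u)$, and then along $n'(\delta u)$. This gives
\[
|\varphi(x)|^2\ll\delta^{-2}\sum_{D\in\mathcal D}\int_{B_3}|D\varphi(xb)|^2\,db.
\]
Consequently $R^2\ll\delta^{-2}\sum_D\int_{B^{-1}B_3}|D\varphi(x'b)|^2db$ for every $x'\in SB$. Now integrate over $x'$.
\end{proof}

\subsection{Initial setup and outline of the proof}
Let $P=T^\eta$, and let $\mathcal P$ be the set of primes in $(P,2P]$. We call a form \emph{amplifiable} if
\begin{equation}\label{good}
\sum_{p\in\mathcal P}|\lambda(p)|\geq PT^{-\eta^2}.
\end{equation}
We take $\mathcal E$ to be the set of cusp forms with $t_f\leq T$ that are not amplifiable.

\subsubsection{Sketch of the proof}
Suppose that $U\asymp T$ and $V=1$, and ignore the cusp. In \S\ref{sec:local} we find functions $\varphi_j$ of bounded $L^2$-norm such that
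\[
L(1/2+it,f\otimes g)\ll T^{1/2}\int_X|\varphi_1\varphi_2\varphi_3|,
\]
and such that $|\varphi_3|$ is essentially constant on each set $xB$. The integral can be large only if the three functions concentrate on a common union $S$ of such sets.

Let $S$ have measure $\mu$, and let an eigenfunction $\varphi$ have mass $m$ on $S$. An amplifier of length $L$ bounds $m^2$ by
\[
L^{-2}\sum_{\ell_1,\ell_2\asymp L}\langle T_{\ell_1}T_{\ell_2}|\varphi1_S|,|\varphi1_S|\rangle.
\]
All terms are nonnegative. We may therefore enlarge $|\varphi1_S|$ to a function that is smooth on boxes, and replace the products $\ell_1\ell_2$ by all integers of size $L^2$. The new function has spectral parameters $O(T^{1/2})$. On such a component the complete Hecke sum is $O(LT^{1/6})$, by \eqref{weyl}. On the constants it is $O(L^3)$. This gives $m\ll T^{1/6}/L+L\mu$, and so $m\ll T^{1/12}\mu^{1/2}$. This is an $L^4$ bound of weak type. Having it for two of the three functions bounds the integral by $T^{1/12}$.

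\section{The local integral}\label{sec:local}

Fix three forms whose parameters make a $T$-admissible triple. A parameter is determined only up to sign, so we may number the forms and choose the signs in such a way that
\[
U=1+|t_3|,\qquad V=1+|d|,\qquad d=t_1-t_2+t_3.
\]
Then $|d|\leq|t_3|$, and hence $|t_1|\asymp|t_2|\asymp T$.

\begin{proposition}\label{local}
There are moderate vectors $w_1,w_2,w_3$ with
\[
I(w_1,w_2,w_3)\gg T^{-1}V^{-1/2},
\]
such that $Dw_3$ is moderate for every $D\in\mathcal D$. Here $\mathcal D$ is the set in Lemma \ref{sobolev} with $\tau=t_3$.
\end{proposition}

We first study the vectors to be used in the first two representations. Let $|t|\asymp T$, let $\tau$ be real with $|\tau-t|\leq V$, and put $\kappa=(t^2-\tau^2)/2\pi$. A vector in the Kirillov model of parameter $t$ will be called a \emph{packet} if it has the shape
\[
W(y)=V^{1/4}y^{i\tau}\rho\big(V^{1/2}(y-1)\big),
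\]
where $\rho$ is smooth, supported in $[0,1]$, and satisfies $\rho^{(j)}\ll_j1$. By \eqref{kirillov}, each of the operators
\begin{equation}\label{ops}
V^{1/2}(\E-2\pi i),\qquad V^{-1/2}(\HH-i\tau),\qquad T^{-1}V^{-1/2}(\F-i\kappa)
\end{equation}
maps packets to packets. For the third, write $\HH'=\HH-i\tau-\frac12$. Then
\[
\F-i\kappa=i\kappa\Big(\frac1y-1\Big)-\frac1{2\pi iy}\big(\HH'^2+2i\tau\HH'\big),\qquad \kappa\ll TV.
\]

\begin{lemma}\label{invariance}
If $W$ is a packet and $|z|\leq T^{-1}V^{-1/2}$, then
\[
\big\||y|^{-1/4}\big(e^{-i\kappa z}n'(z)W-W\big)\big\|\ll|z|TV^{1/2}.
\]
\end{lemma}

\begin{proof}
The difference equals $\int_0^ze^{-i\kappa s}n'(s)(\F-i\kappa)W\,ds$. By \eqref{ops} it is enough to prove that $\||y|^{-1/4}W^s\|\ll1$, where $W^s=n'(s)W$, $W$ is any packet, and $|s|\leq T^{-1}V^{-1/2}$.

We have $n'(-s)\,\E\,n'(s)=\E+2s\HH-s^2\F$. Hence $V^{1/2}(\E-2\pi i)W^s$ is again the translate of a packet by $n'(s)$. It follows that
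\begin{equation}\label{tails}
\|W^s\|\ll1,\qquad\|(y-1)^6W^s\|\ll V^{-3},\qquad\|\F W^s\|+\|\E\F W^s\|\ll TV.
\end{equation}
Smooth vectors are $O(|y|^{1/2})$ at $0$ and decay rapidly at infinity. We may therefore take the Mellin transform $\int(\cdot)|y|^{-\xi}d^\times y$ of the identity
\[
\big((\HH-\tfrac12)^2+t^2\big)W^s=-2\pi iy\,\F W^s
\]
on each half-line, with $\operatorname{Re}\xi=1/3$. On that line $|(\xi-\frac12)^2+t^2|\geq|t|/6$. Plancherel's theorem and \eqref{tails} give
\[
\||y|^{-1/3}W^s\|\ll T^{-1}\||y|^{2/3}\F W^s\|\ll V.
\]
By H\"older's inequality, the norm of $|y|^{-1/4}W^s$ on $|y|\leq1/2$ is $\ll(V^{-3})^{1/4}V^{3/4}=1$. On $|y|>1/2$ it is $\ll\|W^s\|\ll1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{local}]
Fix a nonzero smooth $\rho\geq0$ supported in $[0,1]$. Let $W_1$ be the corresponding packet with $t=t_1$ and $\tau=t_1-d$, and let $\kappa$ refer to this packet. Then $|\kappa|\leq T|d|$. Let $W_2$ be the packet with $t=\tau=t_2$. Put $\Delta=cT^{-1}V^{-1/2}$, where $c$ is a small constant, and define $v\in I(t_3)$ by
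\[
v(z)=\Delta^{-1/2}e^{-i\kappa z}\rho(z/\Delta).
\]
Let $J(z)$ be the inner integral in \eqref{Z}. The integrand of $J(0)$ is nonnegative by the definition of $d$, so $J(0)\asymp1$. By Lemma \ref{invariance} and Cauchy's inequality, $e^{-i\kappa z}J(z)=J(0)+O(c)$ for $|z|\leq\Delta$. For small $c$ we obtain $|\mathcal Z|^2\gg\Delta$, and so $I(W_1,W_2,v)\gg\Delta$.

The quantity $I$ is unchanged when all three vectors are translated by the same element. Put $x=-\kappa/2t_3$. Since $|d|\leq|t_3|$, we have
\[
|x|\leq T,\qquad |x|\Delta\leq c,\qquad |t_3|x^2\Delta^2\leq c^2.
\]
By \eqref{line}, the phase of $(n(x)v)(z)$ is
\[
-2t_3\Big(\log(1+xz)-\frac{xz}{1+xz}\Big).
\]
This is $t_3x^2z^2$ times a fixed analytic function of $xz$. Therefore $(n(x)v)(z)=\Delta^{-1/2}\rho_1(z/\Delta)$, where $\rho_1$ is supported in $[0,2]$ and $\rho_1^{(j)}\ll_j1$.

Let $w_1,w_2,w_3$ be the translates of $W_1,W_2,v$ by $a(\Delta U^{1/2})n(x)$. This matrix and its inverse have entries $O(T^C)$, so the three vectors are moderate. Up to a unimodular constant, $w_3(z)=U^{1/4}\rho_1(U^{1/2}z)$. The formulae following \eqref{line} show that $\delta\F$, $\delta\E$ and $\HH-it_3$ preserve this shape.
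\end{proof}

\section{Complete sums of Hecke operators}

Fix a smooth probability density $\omega$ supported in $B$, equal to a constant times a fixed bump function of $(u,x/\delta,z/\delta)$. In these coordinates, the left and right invariant vector fields attached to $\delta\E$, $\HH$ and $\delta\F$ have bounded smooth coefficients. So every fixed monomial in them sends $\omega$ to a function of $L^1$-norm $O(1)$.

The Eisenstein series with small parameter need separate treatment, because their $L$-functions have poles.

\begin{lemma}\label{eis}
Let $r\in\R$, and let $v\in I(r)$ be of even parity. Suppose that $\|Dv\|\ll_D1$ for all monomials $D$ in $\delta\E,\HH,\delta\F$. Then
\[
E(x,v)\ll(1+|r|)^C\,H(x)^{1/2}\log T.
\]
\end{lemma}

\begin{proof}
Use a smooth partition of unity to split $v(z)$ into $O(\log T)$ pieces $v_Z$. The piece $v_\delta$ is supported on $|z|\ll\delta$, the piece $v_{1/\delta}$ on $|z|\gg1/\delta$, and the others on $|z|\asymp Z$, with $Z$ running dyadically between $\delta$ and $1/\delta$.

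Each fixed Sobolev norm of $a(Z)v_Z$ is bounded by a power of $1+|r|$. For the middle pieces this follows from $z\partial_z=\HH-\frac12-ir$, and for $v_\delta$ from $\partial_z=\F$. The piece $v_{1/\delta}$ reduces to the case of $v_\delta$ under the Weyl element, which exchanges $\E$ with $\F$ and $z$ with $1/z$. The Fourier expansion and the bound $1/\zeta(1+2ir)\ll1+|r|$ now give
\[
E(x,v_Z)=E\big(xa(Z)^{-1},a(Z)v_Z\big)\ll(1+|r|)^C\hgt\big(xa(Z)^{-1}\big)^{1/2}.
\]
Summing over $Z$ proves the lemma.
\end{proof}

\begin{proposition}\label{expansion}
Let $\Psi$ be a bounded function on $X$ supported where $H\leq Y$, and put $F(x)=\int_G\omega(b)\Psi(xb)\,db$. Let $\chi\in C_c^\infty(0,\infty)$ be fixed, and let $1\leq M\leq T^C$. Then
\[
\sum_\ell\chi(\ell/M)\langle T_\ell F,F\rangle\lee\big(M^{3/2}+MY\big)\|\Psi\|_1^2+M^{1/2}U^{\beta/2}\|\Psi\|_2^2.
\]
\end{proposition}

\begin{proof}
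We expand $F$ spectrally in $L^2(X)$. The constant function contributes $O(M^{3/2}\|\Psi\|_1^2)$. On a cuspidal component $\pi$, the operator $\sum\chi(\ell/M)T_\ell$ acts by the scalar
\begin{equation}\label{scalar}
\frac1{2\pi i}\int_{(1/2)}\widetilde\chi(s)M^sL(s,\pi)\,ds\ll M^{1/2}(1+|t_\pi|)^{\beta+\eta},
\end{equation}
by \eqref{weyl}. On the Eisenstein component of parameter $r$ there is an additional term
\begin{equation}\label{polar}
O_A\big(M(1+|r|)^{-A}\log T\big).
\end{equation}
For $|r|\geq1$ it comes from the poles at $s=1\pm ir$. For $|r|<1$ it is the trivial bound for the whole sum.

We have $\|F\|_2\leq\|\Psi\|_2$ and $\|\Omega F\|_2\ll\delta^{-2}\|\Psi\|_2$. On each component, $1+|\Omega|\asymp(1+|t_\pi|)^2$. By H\"older's inequality, the terms \eqref{scalar} contribute $\lee M^{1/2}U^{\beta/2}\|\Psi\|_2^2$ in total.

The norm of the Eisenstein component of $F$ at $r$ is the supremum of $|\langle F,E(\cdot,v)\rangle|$ over unit vectors $v\in I(r)$. This inner product equals $\langle\Psi,E(\cdot,v')\rangle$, where $v'=\int\omega(b)b^{-1}v\,db$. The vector $v'$ satisfies the hypothesis of Lemma \ref{eis}, so the norm is $\lee(1+|r|)^CY^{1/2}\|\Psi\|_1$. The terms \eqref{polar} therefore contribute $\lee MY\|\Psi\|_1^2$.
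\end{proof}

\section{Amplification and the mass of a small set}

\begin{proposition}\label{mass}
Let $\phi=\phi_w$, where $w$ is a moderate vector for an amplifiable form. Let $S\subset X$ be a Borel set on which $H\leq Y$, where $Y\leq T^C$. Then
\[
\int_S|\phi|^2\lee U^{\beta/4}\mu(S)^{1/2}+Y\mu(S).
\]
\end{proposition}

\begin{proof}
Write $\mu=\mu(S)$, $\psi=\phi1_S$ and $m=\|\psi\|_2^2=\langle\phi,\psi\rangle$. We may assume that $m>0$. The set $SB$ contains an embedded ball of radius $\gg\delta/Y$, so $T^{-C}\ll\mu\leq1$. Let $k\geq0$ be the least integer for which
\[
L:=P^k\geq U^{\beta/4}\mu^{-1/2}.
\]
Then $k\leq C/\eta$ and $L\leq PU^{\beta/4}\mu^{-1/2}$.

\emph{Step 1: amplification.} Put
\[
\mathcal A=\sum_{p\in\mathcal P}\operatorname{sgn}(\lambda(p))\,T_p,\qquad\mathcal A_+=\sum_{p\in\mathcal P}T_p.
\]
By \eqref{good}, the eigenvalue of $\mathcal A^k$ on $\phi$ is at least $LT^{-C\eta}$. The function $\mathcal A^k\psi$ is supported where $\hgt\leq(2P)^kY\ll T^C$. Self-adjointness, Cauchy's inequality and Lemma \ref{cusp} give
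\begin{equation}\label{amp}
L^2m^2\lee|\langle\phi,\mathcal A^k\psi\rangle|^2\lee\|\mathcal A^k\psi\|_2^2\leq\big\langle\mathcal A_+^{2k}|\psi|,|\psi|\big\rangle.
\end{equation}

\emph{Step 2: completion.} By the Hecke relations, $T_{p_1}\cdots T_{p_{2k}}$ is a sum of $O(1)$ operators $T_\ell$. Each $\ell$ has the form $p_1\cdots p_{2k}/e^2$, where $e$ is a product of $k-j$ primes from $\mathcal P$ and $0\leq j\leq k$. Such an $\ell$ lies in $[P^{2j},4^kP^{2j}]$, and it arises from $O(P^{k-j})$ tuples. Choose $\chi\geq0$ in $C_c^\infty(0,\infty)$ with $\chi\geq1$ on $[1,4^k]$. Since $\langle T_\ell|\psi|,|\psi|\rangle\geq0$ for every $\ell$,
\begin{equation}\label{complete}
\big\langle\mathcal A_+^{2k}|\psi|,|\psi|\big\rangle\ll\max_{1\leq M\leq L^2}\frac L{M^{1/2}}\sum_\ell\chi(\ell/M)\langle T_\ell|\psi|,|\psi|\rangle.
\end{equation}

\emph{Step 3: smoothing.} Define $\Psi_0,\Psi\geq0$ by
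\[
\Psi_0(x)^2=\frac1{\vol B}\int_B|\psi(xb)|^2db,\qquad\Psi(x)^2=\frac1{\vol B}\int_{B^{-1}B}|\psi(xb)|^2db.
\]
The quantity $\langle T_\ell|\psi|,|\psi|\rangle$ does not change if $\psi$ is translated on the right by $b$. Average over $b\in B$, and apply Cauchy's inequality in $b$ to each term of $T_\ell$. This gives
\[
\langle T_\ell|\psi|,|\psi|\rangle\leq\langle T_\ell\Psi_0,\Psi_0\rangle.
\]
For $b\in B$ we have $\Psi_0(x)\leq\Psi(xb)$. Hence $\Psi_0\leq F$, where $F$ is formed from $\Psi$ as in Proposition \ref{expansion}. We may therefore replace $|\psi|$ by $F$ on the right of \eqref{complete}.

\emph{Step 4: conclusion.} We have $\|\Psi\|_2^2\ll m$. The function $\Psi$ is supported in $SB_C$, where $H\ll Y$. By \eqref{doubling} and Cauchy's inequality, $\|\Psi\|_1^2\ll m\mu$. Now \eqref{amp}, \eqref{complete} and Proposition \ref{expansion} give
\[
L^2m^2\lee Lm\max_{1\leq M\leq L^2}\big(M\mu+M^{1/2}Y\mu+U^{\beta/2}\big).
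\]
Thus $m\lee L\mu+Y\mu+U^{\beta/2}/L$, and the choice of $L$ finishes the proof.
\end{proof}

\section{Forms that are not amplifiable}

\begin{lemma}\label{eisgood}
Every Eisenstein series with $3\leq|t|\leq T$ is amplifiable.
\end{lemma}

\begin{proof}
We have $|\lambda(p)|=|2\cos(t\log p)|\geq1+\operatorname{Re}p^{2it}$. Since $|t|\leq P^{1/\eta}$, the Vinogradov--Korobov zero-free region \cite[Chapter 8]{IK04} gives
\[
\sum_{p\in\mathcal P}p^{2it}\log p=\int_P^{2P}u^{2it}\,du+o(P).
\]
The integral has modulus at most $3P/|1+2it|\leq P/2$. Hence $\sum_{p\in\mathcal P}|\lambda(p)|\gg P/\log P$.
\end{proof}

\begin{lemma}\label{count}
We have $|\mathcal E|\ll T^\eps$ for every $\eps>0$.
\end{lemma}

\begin{proof}
For cusp forms $f,g$ with $t_f,t_g\leq T$, consider the series over squarefree integers
\[
\sideset{}{^\flat}\sum_n\frac{\lambda_f(n^2)\lambda_g(n^2)}{n^s}=L(s,\sym^2f\otimes\sym^2g)\,Q_{f,g}(s).
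\]
By \cite{KS03}, the Satake parameters of this $L$-function are at most $p^{7/16}$ in modulus. So the Euler product $Q_{f,g}(s)$ is holomorphic and uniformly bounded for $\operatorname{Re}s\geq31/32$. The symmetric squares are cuspidal \cite{GJ78}, and they are distinct when $f\neq g$ (Ramakrishnan's appendix to \cite{DK00}). In that case the $L$-function is entire, and it is $O((T|s|)^C)$ in this half-plane by convexity. We shift the contour when $f\neq g$, and use \eqref{moments} when $f=g$. With an absolute constant $C_0\geq1$, this gives
\begin{equation}\label{sieve}
\sideset{}{^\flat}\sum_ne^{-n/N}\Big(\sum_{f\in\mathcal E}\lambda_f(n^2)\Big)^2\ll(NT)^\eps N|\mathcal E|+N^{31/32}T^{C_0}|\mathcal E|^2.
\end{equation}

Let $f\in\mathcal E$. By H\"older's inequality, \eqref{moments} and the failure of \eqref{good},
\[
\sum_{p\in\mathcal P}\lambda_f(p)^2\leq\Big(\sum_{p\in\mathcal P}|\lambda_f(p)|\Big)^{2/3}\Big(\sum_{p\in\mathcal P}\lambda_f(p)^4\Big)^{1/3}=o(|\mathcal P|).
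\]
So the numbers $b_p=-\lambda_f(p^2)=1-\lambda_f(p)^2$ satisfy $\sum b_p\sim\sum|b_p|\sim|\mathcal P|$. Also $\sum b_p^2=o(|\mathcal P|^2)$, by \eqref{moments}. Let $k=\lceil64C_0/\eta\rceil$, and let $\mathcal N$ be the set of products of $k$ distinct primes from $\mathcal P$. Tuples with a repeated prime are negligible, so
\[
(-1)^k\sum_{n\in\mathcal N}\lambda_f(n^2)\sim\frac{|\mathcal P|^k}{k!}\sim|\mathcal N|,
\]
uniformly for $f\in\mathcal E$.

Take $N=(2P)^k$. By Cauchy's inequality, the left side of \eqref{sieve} is $\gg|\mathcal E|^2N(\log T)^{-k}$. The last term of \eqref{sieve} is at most $NT^{-C_0}|\mathcal E|^2$ and can be absorbed. Hence $|\mathcal E|\ll(NT)^\eps(\log T)^k$. This proves the lemma, since $\eps$ is arbitrary and $k$ depends only on $\eta$.
\end{proof}

\section{Proof of Theorem \ref{thm1}}

\begin{proposition}\label{main}
Take three forms whose parameters make a $T$-admissible triple. Suppose that at most one is Eisenstein and at least two are amplifiable. Then $\mathcal L\lee TV^{1/2}U^{\beta/2}$.
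\end{proposition}

\begin{proof}
Take the vectors of Proposition \ref{local}, and put $\varphi_j=\phi_{w_j}$. By \eqref{ichino} it suffices to prove that
\begin{equation}\label{goal}
\int_X|\varphi_1\varphi_2\varphi_3|\lee U^{\beta/4}.
\end{equation}
By \eqref{crude}, the region $H>T^C$ contributes $O(1)$ if $C$ is large. In the rest of $X$, the region $|\varphi_3|\leq1$ contributes $\lee1$, by Lemma \ref{cusp}. What remains is covered by $O(\log^2T)$ sets
\[
S=\{x\in X:\ R<|\varphi_3(x)|\leq2R,\ \ Y/2<H(x)\leq Y\}.
\]
Fix a nonempty one, and put
\[
\mu=\mu(S),\qquad m_1=\int_S|\varphi_1|^2,\qquad m_2=\int_S|\varphi_2|^2,\qquad m_3=\sum_{D\in\mathcal D}\int_{SB_C}|\phi_{Dw_3}|^2.
\]
Lemma \ref{sobolev} gives $R^2\ll m_3/\mu$. By Cauchy's inequality,
\begin{equation}\label{three}
\Big(\int_S|\varphi_1\varphi_2\varphi_3|\Big)^2\ll\frac{m_1m_2m_3}\mu.
\end{equation}
We have $H\asymp Y$ on $SB_C$, and $\mu(SB_C)\ll\mu$ by \eqref{doubling}. So Lemma \ref{cusp} and Proposition \ref{mass} give the following.
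\begin{enumerate}
\item $m_j\lee1$ for every $j$.
\item $m_j\lee1/Y$ if the $j$th form is cuspidal.
\item $m_j\lee U^{\beta/4}\mu^{1/2}+Y\mu$ if the $j$th form is amplifiable.
\end{enumerate}
Suppose first that $Y\mu\leq U^{\beta/4}\mu^{1/2}$. Use (3) for two amplifiable forms and (1) for the remaining form. Then \eqref{three} is $\lee U^{\beta/2}$.

Otherwise, (3) gives $m_j\lee Y\mu$ for some $j$. At least one of the other two forms is cuspidal. Use (2) for it and (1) for the last form. Then \eqref{three} is $\lee1$. This proves \eqref{goal}.
\end{proof}

We can now prove Theorem \ref{thm1}. Lemma \ref{count} bounds the size of $\mathcal E$. If $|t|<3$, then $V\leq U\leq4$, and the theorem is the convexity bound. If $|t|\geq3$, we apply Proposition \ref{main} to $f$, $g$ and the Eisenstein series of parameter $t$. The Eisenstein series is amplifiable by Lemma \ref{eisgood}, and one of $f,g$ is amplifiable by hypothesis. Therefore
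\begin{equation}\label{final1}
L(1/2+it,f\otimes g)\ll T^{1/2+C\eta}\,V^{1/4}\,U^{\beta/4}.
\end{equation}
Take $\beta=1/3$, and $\eta$ small in terms of $\eps$. \qed

\section{Modifications for Theorems \ref{thm2} and \ref{thm3}}

For Theorem \ref{thm2} we apply Proposition \ref{main} to the three cusp forms $f,g,h$. Two of them are amplifiable by hypothesis, so Lemma \ref{eisgood} is not needed. We obtain
\begin{equation}\label{final2}
L(1/2,f\otimes g\otimes h)\ll T^{1+C\eta}\,V^{1/2}\,U^{\beta/2},
\end{equation}
and we again take $\beta=1/3$.

The bounds \eqref{final1} and \eqref{final2} were proved for every $\beta\in[0,1/3]$ for which \eqref{weyl} holds. This gives the first assertion of Theorem \ref{thm3}. The Lindel\"of hypothesis in degree two allows $\beta=0$. When $V\ll1$ and $U\asymp T$, the two bounds are then $T^{1/2+\eps}$ and $T^{1+\eps}$. The conductors are $T^3$ and $T^6$, so both are Weyl bounds. \qed

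\end{document}
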